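\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{claim}{Claim}

\newcommand{\w}{\omega}
\newcommand{\cc}{\mathfrak c}
\newcommand{\aaa}{\mathfrak a}
\newcommand{\bb}{\mathfrak b}
\newcommand{\NN}{\mathcal N}
\newcommand{\MM}{\mathcal M}
\newcommand{\FF}{\mathcal F}
\newcommand{\PPP}{\mathcal P}
\newcommand{\rest}{{\restriction}}
\newcommand{\seq}[1]{\langle #1\rangle}
\newcommand{\EE}{\mathbb E}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
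\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\non}{non}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\pcf}{pcf}
\newcommand{\cfw}[1]{\cf\,[#1]^{\le\w}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Real-valued measurability and the null ideal]{Real-Valued Measurability and the Covering Number of the Null Ideal}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that if Lebesgue measure extends to all sets of reals, then the
line cannot be covered by fewer than continuum many null sets. This
answers a question of Fremlin. The proof rests on a structure theorem: if
$\kappa$ is real-valued measurable and $\lambda<\kappa$, then all subsets
of $\lambda$ are random, for suitable measures, over one elementary
submodel of size less than $\kappa$. We also show that $2^\kappa$ has a
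non-null subset of size $\aleph_1$, answering a second question of
Fremlin.
\end{abstract}

\maketitle

\section{Introduction}

A cardinal $\kappa$ is \emph{real-valued measurable} if $\PPP\kappa$
carries an atomless, $\kappa$-additive probability measure. (Fremlin's
term is \emph{atomlessly measurable}; our general references are his
survey \cite{FremlinRVM} and \cite[Chapter 54]{Fremlin5}.) Such a cardinal
exists exactly when Lebesgue measure has a countably additive extension to
all sets of reals (Ulam \cite{Ulam}). Solovay \cite{Solovay} obtained one
by adding at least $\kappa$ many random reals to a model in which $\kappa$
is measurable. In his model the continuum $\cc$ may be $\kappa$, or it may
be much larger.

Several features of that model are known to follow from real-valued
measurability alone. For the null ideal $\NN$ we have
$\non(\NN)=\aleph_1$ and $\cov(\NN)\ge\kappa$ (see
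\cite[\S544]{Fremlin5}). Gitik and Shelah proved that the measure algebra
of $\kappa$ has Maharam type greater than $\kappa$ (\cite{GS89}), and used
pcf theory to derive restrictions on cardinal arithmetic (\cite{GS93}).
Other features do not follow. Gitik and Shelah (\cite{GS01}) showed that a
real-valued measurable cardinal need not come from Solovay's construction,
and Fuchino, Greenberg and Shelah (\cite{FGS}) found a measure-theoretic
property of Solovay's model which fails in another model of real-valued
measurability.

The introduction to \cite{FGS} singles out one property of Solovay's model
whose status was unknown: the equation
\[ \cov(\NN)=\cc. \]
Whether it follows from the existence of a real-valued measurable cardinal
is one of Fremlin's problems (\cite[544Z]{Fremlin5}). The bound
$\cov(\NN)\ge\kappa$ settles the case $\kappa=\cc$, but leaves open, for
example, whether one can have $\cov(\NN)=\kappa$ and $\cc=\kappa^+$. On
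the same list Fremlin asks whether the least size of a non-null subset of
$2^\kappa$ can exceed $\aleph_1$; this was open for $\kappa=\cc$ as well.

We answer both questions. If there is a real-valued measurable cardinal,
then $\cov(\NN)=\cc$ (Theorem \ref{thm:main}), with no assumption on
cardinal arithmetic. It follows that every entry of Cicho\'n's diagram
other than $\bb$ and $\mathfrak d$ has the value it has in Solovay's model
(Corollary \ref{cor:cichon}). And if $\kappa$ is real-valued measurable,
then $2^\kappa$ has a non-null subset of size $\aleph_1$ (Theorem
\ref{thm:non}).

The reason behind both results is that \emph{locally}, every model of
real-valued measurability is a random extension. For each $\lambda<\kappa$
there is an elementary submodel $N$ of size less than $\kappa$ such that
every subset of $\lambda$ is generic over $N$ for some measure algebra in
$N$ (Theorem \ref{thm:ground}). This allows us to treat any small
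configuration of reals as a family of random variables, and to use
martingales and conditional independence. It remains to pass from small
configurations to a family of $\theta$ null sets, where
$\kappa\le\theta<\cc$. The difficulty is that no structure of size $\theta$
containing the family is closed under countable sequences. As a substitute
for closure we use a form of Shelah's revised GCH theorem (\cite{Sh460}),
whose hypothesis we verify in Section \ref{sec:cover}. That theorem covers
a small set only by a union of boundedly many members of a fixed family.
To compensate, we construct many candidates for a random real at once, in
such a way that each member of the family spoils only a few of them.

\subsection{Notation}

Throughout, $\kappa$ is a real-valued measurable cardinal. Thus $\kappa$
is weakly inaccessible and $\kappa\le\cc$ (\cite{Ulam}). A set is
\emph{small} if its size is less than $\kappa$.

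We fix a witnessing measure $\nu$ on $\kappa$ which is \emph{normal}: a
regressive function on a set of positive measure is constant on a set of
positive measure (\cite{Solovay}). ``Almost every $k<\kappa$'' refers to
$\nu$.

A \emph{real} is an element of $2^\w$. The symbol $\subset$ allows
equality. We write $\cf\,[\theta]^{\le\rho}$ for the least size of a family
of subsets of $\theta$, each of size at most $\rho$, which is cofinal
under inclusion among such subsets.

A \emph{model} is an elementary submodel of $H(\chi)$, for a fixed large
regular $\chi$. If $N$ is a model, $\lambda+1\subset N$, $A\in N$ and
$|A|\le\lambda$, then $A\subset N$.

\subsection{Measure theory}

\subsubsection*{Baire measures}

The \emph{Baire} subsets of $2^K$ form the $\sigma$-algebra generated by
the clopen sets. A map is \emph{Baire} if it is measurable with respect to
these algebras. Every Baire set, and every Baire map into $2^\w$ or
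$\mathbb R$, depends on only countably many coordinates. A tuple or a
sequence of points of such spaces is regarded as a point of their product.
If $B\subset 2^K\times 2^I$ then $B_y=\{z:(y,z)\in B\}$.

A \emph{measure} on $2^K$ is a probability measure on its Baire sets. The
usual product measure is $m_K$, and $\NN_K$ is the ideal generated by the
$m_K$-null Baire sets; so $\NN=\NN_\w$. The least number of members of
$\NN_K$ which cover $2^K$ is $\cov(\NN_K)$, and the least size of a subset
of $2^K$ outside $\NN_K$ is $\non(\NN_K)$.

A set $X\subset 2^K$ is \emph{full} for a measure $\mu$ if its outer
measure $\mu^*(X)$ is $1$. A \emph{hull} of $X$ is a Baire set $H\supset X$
with $\mu(H)=\mu^*(X)$. If $\mu^*(X)>0$, then $X$ is full for the
normalized restriction of $\mu$ to a hull of $X$.

\subsubsection*{Conditioning}

Given a measure on a product of spaces, we regard the projections to the
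factors as random variables, and print them in boldface. Recall that $\bx$
and $\by'$ are \emph{conditionally independent given} $\by$ if
\[ \Pr(\bx\in A\mid \by,\by')=\Pr(\bx\in A\mid\by) \]
almost surely, for every Baire set $A$. It is enough to check this for
clopen $A$. The relation is symmetric in $\bx$ and $\by'$, and it implies
that $\EE(f(\by,\bx)\mid\by,\by')=\EE(f(\by,\bx)\mid\by)$ for all bounded
Baire $f$.

\begin{fact}\label{fact:mart}
Consider random variables $\bw$, $\by$ and
$\bar\bx=\seq{\bx_\xi}_{\xi<\delta}$, where $\bw$ ranges over a space with
at most $\rho$ coordinates and $\rho$ is infinite.
\begin{enumerate}
\item For all but at most $\rho$ many $\xi<\delta$, the variables $\bw$
and $\bx_\xi$ are conditionally independent given
$(\by,\bar\bx\rest\xi)$.
\item If $\cf\delta>\rho$, then for all sufficiently large $\xi<\delta$,
the variables $\bw$ and $\bar\bx\rest[\xi,\delta)$ are conditionally
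independent given $(\by,\bar\bx\rest\xi)$.
\end{enumerate}
\end{fact}

\begin{proof}
There are at most $\rho$ clopen sets $A$ to consider. For each of them let
$M_\xi=\Pr(\bw\in A\mid\by,\bar\bx\rest\xi)$, for $\xi\le\delta$. The
increments $M_{\xi+1}-M_\xi$ are orthogonal in $L^2$, and their squared
norms add up to at most $1$. So only countably many are nonzero, which
gives (1). For (2), note that $M_\delta$ depends on only countably many
coordinates.
\end{proof}

\section{Randomness over small models}\label{sec:ground}

\subsection{Grounds}

\begin{definition}
Let $N$ be a model, let $K\in N$ and let $x\in 2^K$. A measure $\pi\in N$
on $2^K$ is a \emph{law} of $x$ over $N$ if $x$ belongs to no $\pi$-null
Baire set which is an element of $N$.

For an infinite cardinal $\lambda$, a \emph{$\lambda$-ground} is a small
model $N\supset\lambda+1$ over which every point of $2^\lambda$ has a law.
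\end{definition}

In the language of forcing, $\pi$ is a law of $x$ if $x$ is generic over
$N$ for the measure algebra of $\pi$. Laws are not unique. If $\pi$ is a
law of $x$ and $F\in N$ is a Baire map, then the image of $\pi$ under $F$
is a law of $F(x)$. In particular, over a $\lambda$-ground $N$ every point
of $2^K$ has a law, provided that $K\in N$ and $|K|\le\lambda$.

\begin{theorem}\label{thm:ground}
For every infinite $\lambda<\kappa$, every small subset of $H(\chi)$ is
contained in a $\lambda$-ground.
\end{theorem}

We need two lemmas. The first is a use of Fubini's theorem of a kind which
is standard in the subject (compare \cite[\S\S543--544]{Fremlin5}).

\begin{lemma}\label{lem:fubini}
Let $\mu$ be a measure on $2^\lambda$, where $\lambda<\kappa$, and let
$E_k$, for $k<\kappa$, be $\mu$-null Baire sets. Then there is a $\mu$-null
Baire set $Z$ such that $\nu\{k: x\in E_k\}=0$ for every $x\notin Z$.
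\end{lemma}

\begin{proof}
Say that $E_k$ depends only on the coordinates $a_n(k)$, $n<\w$. By
$\kappa$-additivity, each function $a_n\colon\kappa\to\lambda$ takes only
countably many values outside a null set. So after replacing $E_k$ by the
empty set for a null set of $k$, we may assume that all the $E_k$ depend
on one countable set $J\subset\lambda$. By regularity of measures on $2^J$
we may also assume that they are $G_\delta$ sets. Then
$\{(x,k):x\in E_k\}$ belongs to the product of the Baire algebra with
$\PPP\kappa$. By Fubini's theorem, the set of $x$ with
$\nu\{k:x\in E_k\}>0$ is Baire and $\mu$-null.
\end{proof}

\begin{lemma}\label{lem:orth}
Let $\lambda<\kappa$ and let $X\subset 2^\lambda$ be small. Then every
family of pairwise orthogonal measures for which $X$ is full is small.
\end{lemma}

\begin{proof}
Suppose that $\mu_k$, for $k<\kappa$, are pairwise orthogonal, and that
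$X$ is full for each of them. Let $\mu=\int\mu_k\,d\nu(k)$. The
$\mu$-absolutely continuous parts of the $\mu_k$ have densities with almost
disjoint supports, so only countably many of them are nonzero. Hence for
almost every $k$ there is a Baire set $E_k$ with $\mu(E_k)=0$ and
$\mu_k(E_k)=1$; for the other $k$ let $E_k$ be empty. Let $Z$ be given by
Lemma \ref{lem:fubini}.

Since $\mu(Z)=0$, we have $\mu_k(Z)=0$ for almost every $k$. Since $X$ is
small, we have $X\cap E_k\subset Z$ for almost every $k$. So for almost
every $k$, the set $X$ is contained in the $\mu_k$-null set
$Z\cup(2^\lambda\setminus E_k)$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ground}]
Suppose that the small set $A$ is contained in no $\lambda$-ground. Build
a continuous increasing chain $\seq{N_i}_{i<\kappa}$ of small models, with
$A\cup(\lambda+1)\subset N_0$, $i\subset N_i$ and $N_i\in N_{i+1}$. Choose
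points $x_i\in 2^\lambda\cap N_{i+1}$ such that $x_i$ has no law over
$N_i$. Define a measure $\mu$ on $2^\lambda$ by
\[ \mu(B)=\nu\{i:x_i\in B\}, \]
and let $X_k=2^\lambda\cap N_k$.

There is some $k$ with $\mu^*(X_k)>0$. Otherwise choose $\mu$-null Baire
sets $E_k\supset X_k$. Each $x_i$ lies in $E_k$ for all $k>i$, so the set
$Z$ of Lemma \ref{lem:fubini} contains every $x_i$. But then $\mu(Z)=1$.

Fix such a $k$. In $N_{k+1}$ there is a maximal family $\mathcal O$ of
pairwise orthogonal measures for which $X_k$ is full. It is small by Lemma
\ref{lem:orth}, so $\mathcal O\subset\bigcup_{i<\kappa}N_i$. As $X_k$ is
full for a normalized restriction of $\mu$, some $\pi\in\mathcal O$ is not
orthogonal to $\mu$. So there is a Baire set $C$ with $\mu(C)>0$ on which
$\mu$ is absolutely continuous with respect to $\pi$.

The limit ordinals $i$ such that $x_i\in C$ and $\pi\in N_i$ form a set of
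positive measure. For each such $i$ there is a $\pi$-null Baire set in
$N_i$ which contains $x_i$, because $\pi$ is not a law of $x_i$ over $N_i$.
By continuity of the chain and normality of $\nu$, for a positive set of
$i$ these null sets come from one fixed $N_j$. Since $N_j$ is small, one
set $E$ serves for a positive set of $i$. Then $\mu(C\cap E)>0$ and
$\pi(E)=0$, contrary to the choice of $C$.
\end{proof}

Grounds have the covering property which one expects of a c.c.c.\
extension. (For the last assertion of the next lemma compare
\cite[\S542]{Fremlin5}.)

\begin{lemma}\label{lem:slalom}
Let $N$ be a $\lambda$-ground and let $\rho\le\lambda$ be an infinite
cardinal. Every subset of $\lambda$ of size at most $\rho$ is contained in
a member of $N$ of size at most $\rho$. Consequently
$\cf\,[\lambda]^{\le\rho}<\kappa$ whenever $\rho$ and $\lambda$ are
infinite and less than $\kappa$.
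\end{lemma}

\begin{proof}
Let $f\colon\rho\to\lambda$, let $x\in 2^{\rho\times\lambda}$ be the
characteristic function of its graph, and let $\pi$ be a law of $x$. Let
$A_{\xi,\alpha}$ be the set of points with value $1$ at $(\xi,\alpha)$. In
$N$ choose countable sets $S_\xi\subset\lambda$, for $\xi<\rho$, such that
$\bigcup_{\alpha\in S_\xi}A_{\xi,\alpha}$ contains every $A_{\xi,\beta}$
up to a $\pi$-null set. As $x\in A_{\xi,f(\xi)}$, it follows that
$x\in A_{\xi,\alpha}$ for some $\alpha\in S_\xi$; that is,
$f(\xi)\in S_\xi$. So $\bigcup_{\xi<\rho}S_\xi\in N$ covers the range of
$f$.
\end{proof}

\subsection{Relative randomness}

For the rest of this section $N$ is a $\lambda$-ground. All index sets
belong to $N$ and have size at most $\lambda$, and all sequences have
length at most $\lambda$. Thus every tuple which we consider has a law
over $N$, and the individual indices belong to $N$.

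\begin{definition}
For $y\in 2^K$, let $N[y]$ be the set of points $F(y)$, where $F\in N$ is
a Baire map from $2^K$ to some $2^{K'}$.

Let $\mu\in N$ be a measure on $2^I$. A \emph{$\mu$-test} is a Baire set
$B\subset 2^K\times 2^I$ all of whose sections $B_y$ are $\mu$-null. A point
$z\in 2^I$ is \emph{$\mu$-random over $N[y]$} if $z\notin B_y$ for every
$\mu$-test $B\in N$. When $\mu=m_I$ we omit it from the terminology.
\end{definition}

Note that $|N[y]|\le|N|$, and that the points which are not $\mu$-random
over $N[y]$ are covered by $|N|$ many $\mu$-null Baire sets. If
$y'\in N[y]$, then $N[y']\subset N[y]$, and $\mu$-randomness over $N[y]$
implies $\mu$-randomness over $N[y']$.

\begin{lemma}\label{lem:code}
Let $\mu\in N$ be a measure on $2^I$ and let $E$ be a $\mu$-null Baire set,
not necessarily in $N$. There is a real $t$ such that no point of $E$ is
$\mu$-random over $N[t]$.
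\end{lemma}

\begin{proof}
By Lemma \ref{lem:slalom}, $E$ depends on a countable set $J\subset I$
which is in $N$. In $N$, code sequences of open subsets of $2^J$ by reals.
Let $B_t\subset 2^I$ be the set determined by the intersection of the
sequence coded by $t$ if that set is $\mu$-null, and let $B_t$ be empty
otherwise. Then $B\in N$ is a $\mu$-test, and by regularity $E\subset B_t$
for some $t$.
\end{proof}

The next lemma translates properties of a point into properties of its
law.

\begin{lemma}\label{lem:law}
Let $\pi$ be a law of $(y,z)$, and let $\pi_1$ be its first marginal.
\begin{enumerate}
\item Suppose that $z$ is $\mu$-random over $N[y]$. Then $(y,z)$ belongs to
every $(\pi_1\times\mu)$-conull Baire set in $N$.
\item Suppose that $z$ is a real and $z\notin N[y]$. Let $Q\in N$ be a
regular conditional distribution of $\bz$ given $\by$. Then
$Q(y,\{z\})=0$.
\end{enumerate}
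\end{lemma}

\begin{proof}
(1) Let $D\in N$ be $(\pi_1\times\mu)$-null. The set
$Z=\{y':\mu(D_{y'})>0\}$ is $\pi_1$-null and belongs to $N$, so
$y\notin Z$. The part of $D$ which lies over the complement of $Z$ is a
$\mu$-test in $N$. So $(y,z)\notin D$.

(2) The set $\{(y',z'):Q(y',\{z'\})>0\}$ is Baire, depends on countably
many coordinates, and has countable sections. By the Lusin--Novikov
theorem (\cite[18.10]{Kechris}) it is covered by the graphs of countably
many Baire maps, and these can be chosen in $N$.
\end{proof}

We apply (1) as follows. By the Lebesgue decomposition theorem there are,
in $N$, a $(\pi_1\times\mu)$-conull Baire set $C$ and a Baire function
$h\ge0$, vanishing outside $C$, such that the restriction of $\pi$ to $C$ is
$h\cdot(\pi_1\times\mu)$. We call $(C,h)$ a \emph{density of $\bz$ over
$\by$}, with respect to $\mu$. If $z$ is $\mu$-random over $N[y]$, then
$(y,z)\in C$.

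\begin{lemma}\label{lem:transfer}
Let $\pi$ be a law of $(y,y',x)$ under which $\bx$ and $\by'$ are
conditionally independent given $\by$.
\begin{enumerate}
\item If $z\in N[y,x]$ is $\mu$-random over $N[y]$, then it is
$\mu$-random over $N[y,y']$.
\item If $x$ is a real and $x\notin N[y]$, then $x\notin N[y,y']$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $z=F(y,x)$ with $F\in N$, let $\bz=F(\by,\bx)$, and let
$(C,h)\in N$ be a density of $\bz$ over $\by$ with respect to $\mu$. For
every bounded Baire function $f$, conditional independence gives
\[ \EE\bigl(f(\bz)1_C(\by,\bz)\mid\by,\by'\bigr)
 =\EE\bigl(f(\bz)1_C(\by,\bz)\mid\by\bigr)
 =\int f(v)h(\by,v)\,d\mu(v). \]
So on the event $(\by,\bz)\in C$, the distribution of $(\by,\by',\bz)$ is
absolutely continuous with respect to the product of $\mu$ with the
distribution of $(\by,\by')$. Hence for each $\mu$-test $B\in N$, the event
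\[ (\by,\bz)\in C\quad\text{and}\quad(\by,\by',\bz)\in B \]
is $\pi$-null. It belongs to $N$, and $(y,z)\in C$. So
$(y,y',z)\notin B$.

(2) Let $Q\in N$ be a regular conditional distribution of $\bx$ given
$\by$. It is also one given $(\by,\by')$. So for each Baire map $F\in N$,
the event ``$\bx=F(\by,\by')$ and $Q(\by,\{\bx\})=0$'' is $\pi$-null. By
Lemma \ref{lem:law}(2) we have $Q(y,\{x\})=0$, and therefore
$x\ne F(y,y')$.
\end{proof}

Together with Fact \ref{fact:mart}(1), this shows that a short parameter
can affect only a few terms of a long sequence.

\begin{corollary}\label{cor:few}
Let $\bar x=\seq{x_\xi}_{\xi<\delta}$, $y$ and $w$ be given, where $w$ lies
in a space with at most $\rho$ coordinates and $\rho$ is infinite. For all
but at most $\rho$ many $\xi<\delta$, both of the following hold.
\begin{enumerate}
\item If $x_\xi$ is $\mu$-random over $N[y,\bar x\rest\xi]$, then it is
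$\mu$-random over $N[y,w,\bar x\rest\xi]$.
\item If $x_\xi$ is a real outside $N[y,\bar x\rest\xi]$, then it is
outside $N[y,w,\bar x\rest\xi]$.
\end{enumerate}
\end{corollary}

The parameter $y$ may be absent.

\subsection{Two sources of random points}

The first source is a sequence of reals, each of which is new over its
predecessors. The proof uses the conditional distribution transform
(Rosenblatt \cite{Rosenblatt}).

\begin{lemma}\label{lem:extract}
Let $\bar x=\seq{x_\zeta}_{\zeta<\iota}$ be a sequence of reals such that
$x_\zeta\notin N[y,\bar x\rest\zeta]$ for all $\zeta<\iota$. Then
$N[y,\bar x]$ contains a point of $2^\iota$ which is random over $N[y]$.
\end{lemma}

\begin{proof}
Let $\pi$ be a law of $(y,\bar x)$, and order the reals lexicographically.
In $N$ choose, for each $\zeta$, a regular conditional distribution of
$\bx_\zeta$ given $(\by,\bar\bx\rest\zeta)$. Let $a_\zeta$ be the measure
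which it gives to $\{s:s<\bx_\zeta\}$, and let $d_\zeta$ be the measure
which it gives to $\{\bx_\zeta\}$. These are Baire functions of
$(\by,\bar\bx)$. Define $\bu\in 2^\iota$ by letting $\bu(\zeta)=1$ if and
only if $a_\zeta>1/2$. Let $u\in N[y,\bar x]$ be the value of $\bu$ at
$(y,\bar x)$.

Enlarge the probability space by independent variables $\bv_\zeta$,
uniformly distributed on $[0,1]$. Then $a_\zeta+\bv_\zeta d_\zeta$ is
uniformly distributed and is independent of
$(\by,\bar\bx\rest\zeta,\bar\bv\rest\zeta)$. Let $\bu'(\zeta)=1$ if and
only if $a_\zeta+\bv_\zeta d_\zeta>1/2$. Then $\bu'$ has distribution
$m_\iota$ and is independent of $\by$, and $\bu'(\zeta)=\bu(\zeta)$
whenever $d_\zeta=0$.

Let $B\in N$ be a test, and let $J\in N$ be a countable subset of $\iota$
which contains the coordinates of $2^\iota$ on which $B$ depends. Almost
surely $(\by,\bu')\notin B$. So the event
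\[ (\by,\bu)\in B\quad\text{and}\quad d_\zeta=0\text{ for all }\zeta\in J \]
is $\pi$-null, and it belongs to $N$. By Lemma \ref{lem:law}(2), every
$d_\zeta$ vanishes at $(y,\bar x)$. Hence $u\notin B_y$.
\end{proof}

An infinite sequence of reals, each random over its predecessors, need not
be random as a whole. The second source of random points is the
observation that for uncountable \emph{columns} in place of reals, this
failure is confined to countably many rows.

\begin{lemma}\label{lem:rows}
Let $\delta$ be a countable ordinal, and let $\bar z=\seq{z_n}_{n<\delta}$
be points of $2^I$ such that each $z_n$ is random over
$N[y,\bar z\rest n]$. Then for all but countably many $\zeta\in I$, the
row $\seq{z_n(\zeta)}_{n<\delta}\in 2^\delta$ is random over $N[y]$.
\end{lemma}

\begin{proof}
Let $\pi$ be a law of $(y,\bar z)$. In $N$ choose a sequence
$\seq{(C_n,h_n)}_{n<\delta}$, where $(C_n,h_n)$ is a density of $\bz_n$ over
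$(\by,\bar\bz\rest n)$ with respect to $m_I$. We regard each $C_n$ as an
event; it contains $(y,\bar z)$. For all but countably many $\zeta\in I$,
no $h_n$ depends on the coordinate $\bz_n(\zeta)$. Fix such a $\zeta$. Then
for every $n$,
\[ \Pr\bigl(C_n\text{ and }\bz_n(\zeta)=0\mid\by,\bar\bz\rest n\bigr)
 =\tfrac12\Pr\bigl(C_n\mid\by,\bar\bz\rest n\bigr). \]

Enlarge the probability space by independent fair bits $\bv_n$. Let
$\mathbf e_n=\bz_n(\zeta)$ on $C_n$, and let $\mathbf e_n=\bv_n$ elsewhere.
Then $\mathbf e_n$ is a fair bit independent of
$(\by,\bar\bz\rest n,\bar\bv\rest n)$, and these variables determine the
earlier $\mathbf e_k$. So $\seq{\mathbf e_n}_{n<\delta}$ has distribution
$m_\delta$ and is independent of $\by$. Thus for each test $B\in N$, the
event ``all $C_n$ hold and $\seq{\bz_n(\zeta)}_{n<\delta}\in B_{\by}$'' is
$\pi$-null. It belongs to $N$, so $\seq{z_n(\zeta)}_{n<\delta}\notin B_y$.
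\end{proof}

\section{Covering sets of ordinals}\label{sec:cover}

In this section we prove the following.

\begin{proposition}\label{prop:RG}
For every infinite cardinal $\theta$ there is an infinite cardinal
$\sigma<\kappa$ with the following property. For every infinite
$\lambda<\kappa$ there is a family $\FF\subset[\theta]^{\le\lambda}$, either
small or of size at most $\theta$, such that every subset of $\theta$ of
size at most $\lambda$ is covered by at most $\sigma$ members of $\FF$.
\end{proposition}

We say that such a $\sigma$ \emph{works for} $\theta$. Every larger small
cardinal then works too. What matters is that $\sigma$ does not depend on
$\lambda$.

If $\kappa$ were strongly inaccessible, the proposition would be the usual
revised GCH theorem (\cite[1.2, 1.2A]{Sh460}). Since $\kappa\le\cc$, we use
a version which does not mention exponentiation. For a set $\aaa$ of
regular cardinals, $\pcf_\sigma(\aaa)$ is the set of true cofinalities of
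the products $\prod\aaa/J$, where $J$ is a proper $\sigma$-complete ideal
on $\aaa$ for which the true cofinality exists. The cardinal
$\cov(\theta,\tau,\tau,\sigma)$ is the least size of a family
$\FF\subset[\theta]^{<\tau}$ such that every member of $[\theta]^{<\tau}$
is covered by fewer than $\sigma$ members of $\FF$.

\begin{theorem}[{Shelah \cite[Theorem 2.10]{Sh460}}]\label{thm:shelah}
Let $\tau$ be a singular cardinal and let $\theta>\tau$. Suppose that for
every sufficiently large regular $\sigma<\tau$, and every set $\aaa$ of
fewer than $\tau$ regular cardinals in the interval $(\tau,\theta)$, we
have $|\theta\cap\pcf_\sigma(\aaa)|<\tau$. Then
$\cov(\theta,\tau,\tau,\sigma)=\theta$ for every sufficiently large
$\sigma<\tau$.
\end{theorem}

\subsection{Free sequences of sets}

Call a sequence $\seq{A_l}_{l<\delta}$ of sets \emph{free} if no $A_l$ is
covered by $\aleph_1$ or fewer of the sets $A_k$, $k<l$.

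\begin{lemma}\label{lem:free1}
If $\lambda<\kappa$, then there is no free sequence of subsets of
$\lambda$ of length $\kappa$.
\end{lemma}

\begin{proof}
We may assume that $\lambda$ is an uncountable cardinal. Let
$\seq{A_k}_{k<\kappa}$ be subsets of $\lambda$, let $x_k\in 2^\lambda$ be
the characteristic function of $A_k$, and let $\mu(B)=\nu\{k:x_k\in B\}$.
Among the sets $L\subset\kappa$ of size at most $\aleph_1$, choose one for
which $X=\{x_k:k\in L\}$ has the largest outer measure. The maximum is
attained, since we can take countable unions. We show that $X$ is full.

Suppose that a hull $H$ of $X$ has measure less than $1$. Let $N$ be a
$\lambda$-ground with $\mu\in N$. A union of $|N|$ many $\mu$-null Baire
sets contains $x_k$ for only a $\nu$-null set of $k$. So we can choose
$k_\xi$, for $\xi<\w_1$, such that $x_{k_\xi}\notin H$ and $x_{k_\xi}$ is
$\mu$-random over $N[\seq{x_{k_\eta}}_{\eta<\xi}]$. By Lemma \ref{lem:code}
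and Corollary \ref{cor:few}(1), each $\mu$-null Baire set contains
$x_{k_\xi}$ for only countably many $\xi$. So $\{x_{k_\xi}:\xi<\w_1\}$ has
positive outer measure, and it is disjoint from $H$. This contradicts the
choice of $L$.

As $X$ is full, every $\alpha<\lambda$ with $\nu\{k:\alpha\in A_k\}>0$
belongs to $\bigcup_{k\in L}A_k$. By $\kappa$-additivity, almost every
$A_l$ consists only of such $\alpha$. Hence
$A_l\subset\bigcup_{k\in L}A_k$ for some $l>\sup L$.
\end{proof}

To make this uniform we use Solovay's theorem that a real-valued
measurable cardinal remains real-valued measurable after forcing with any
measure algebra (\cite{Solovay}; see also \cite[\S555]{Fremlin5}).

\begin{lemma}\label{lem:free2}
For every $\lambda<\kappa$ there is a cardinal $\rho(\lambda)<\kappa$ such
that there is no free sequence of subsets of $\lambda$ of length
$\rho(\lambda)$.
\end{lemma}

\begin{proof}
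Suppose that for each $k<\kappa$ there is a free sequence
$\seq{A^k_l}_{l<k}$ of subsets of $\lambda$. Let $G$ be generic for the
measure algebra of $\nu$. In $V[G]$, for $l<\kappa$ let
\[ A_l=\bigl\{\alpha<\lambda:\{k>l:\alpha\in A^k_l\}\in G\bigr\}. \]
We show that $\seq{A_l}_{l<\kappa}$ is free. This contradicts Lemma
\ref{lem:free1}, applied in $V[G]$.

Let $l<\kappa$, and let $L\subset l$ have size at most $\aleph_1$. By the
countable chain condition we may enlarge $L$ and assume that $L\in V$. In
$V$ choose, for each $k>l$, some
$\alpha(k)\in A^k_l\setminus\bigcup_{j\in L}A^k_j$. By $\kappa$-additivity
and genericity there is an $\alpha<\lambda$ such that
$\{k>l:\alpha(k)=\alpha\}\in G$. Then
$\alpha\in A_l\setminus\bigcup_{j\in L}A_j$.
\end{proof}

\subsection{Possible cofinalities}

We recall the generator theorem of pcf theory (see \cite{AM}). If $\aaa$
is a set of regular cardinals with $|\aaa|<\min\aaa$, then there are sets
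$\bb_\gamma\subset\aaa$, for $\gamma\in\pcf(\aaa)$, such that for every
ultrafilter $D$ on $\aaa$, the cofinality of $\prod\aaa/D$ is the least
$\gamma$ with $\bb_\gamma\in D$.

\begin{lemma}\label{lem:pcf}
Let $\aaa$ be a small set of regular cardinals with $|\aaa|<\min\aaa$, and
let $\sigma\ge\aleph_2$. Then $|\pcf_\sigma(\aaa)|<\rho(|\aaa|)$.
\end{lemma}

\begin{proof}
Let $\gamma\in\pcf_\sigma(\aaa)$, as witnessed by the ideal $J$. For every
ultrafilter $D$ disjoint from $J$, the cofinality of $\prod\aaa/D$ is
$\gamma$. So $\aaa\setminus\bb_\gamma\in J$, and $\bb_\beta\in J$ for all
$\beta<\gamma$ in $\pcf(\aaa)$. As $J$ is proper and $\aleph_2$-complete,
$\bb_\gamma$ is not covered by $\aleph_1$ of the sets $\bb_\beta$ with
$\beta<\gamma$. Thus the sets $\bb_\gamma$, for
$\gamma\in\pcf_\sigma(\aaa)$ in increasing order, form a free sequence.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:RG}]
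If $\theta<\kappa$, then by Lemma \ref{lem:slalom} we can take for $\FF$ a
small cofinal subfamily of $[\theta]^{\le\lambda}$. Suppose that
$\theta\ge\kappa$.

Let $S$ be the set of cardinals $\tau$ of countable cofinality such that
$\aleph_2<\tau<\kappa$ and $\rho(\lambda)<\tau$ for all $\lambda<\tau$. It
is stationary in $\kappa$. By Lemma \ref{lem:pcf} and Theorem
\ref{thm:shelah}, for each $\tau\in S$ there is an infinite $\sigma<\tau$
such that $\cov(\theta,\tau,\tau,\sigma)=\theta$. By Fodor's lemma, one
$\sigma$ serves for unboundedly many $\tau\in S$.

Given $\lambda$, choose such a $\tau>\lambda$ and a witnessing family
$\FF_0\subset[\theta]^{<\tau}$. Using Lemma \ref{lem:slalom}, replace each
$X\in\FF_0$ by a small cofinal subfamily of $[X]^{\le\lambda}$. The
resulting family is as required.
\end{proof}

\section{The covering number of the null ideal}

\begin{theorem}\label{thm:main}
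If there is a real-valued measurable cardinal, then $\cov(\NN)=\cc$.
\end{theorem}

Given $\theta<\cc$ many null sets, we look for a real outside all of them.
There are two cases, according to whether $\cfw{\theta}$ is less than
$\cc$. The second case does occur: if we add $\theta=\kappa^{+\w}$ random
reals to a model of GCH in which $\kappa$ is measurable, then
$\cfw{\theta}=\theta^+=\cc$. In the first case we prove a stronger
statement, which is then used for the second.

\subsection{When there are few countable sets}

\begin{proposition}\label{prop:first}
Let $\theta$ be an infinite cardinal such that $\cfw{\theta}<\cc$. Then
$\cov(\NN_\iota)>\theta$ for every infinite cardinal $\iota<\kappa$.
\end{proposition}

\begin{proof}
Suppose that the null Baire sets $E_\alpha$, for $\alpha<\theta$, cover
$2^\iota$. Let $\sigma\ge\iota^+$ work for $\theta$. By Lemma
\ref{lem:slalom} there is a cardinal $\lambda<\kappa$ greater than both
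$\sigma$ and $\cfw{\sigma}$. Let $N$ be a $\lambda$-ground, and let
$\FF\subset[\theta]^{\le\lambda}$ be given by Proposition \ref{prop:RG}. We
may assume that the members of $\FF$ are nonempty.

For each $\alpha<\theta$ let $t_\alpha$ be a real given for $E_\alpha$ by
Lemma \ref{lem:code}. For $X\in\FF$ let $y_X\in(2^\w)^\lambda$ list the
reals $t_\alpha$, $\alpha\in X$. Thus
\begin{equation}\label{eq:avoid}
\text{a point which is random over $N[y_X]$ lies in no $E_\alpha$ with
$\alpha\in X$.}
\end{equation}

\medskip
\noindent\emph{A long sequence of new reals.}
There is a cofinal family $\mathcal S$ of nonempty countable subsets of
$\FF$ with $|\mathcal S|<\cc$. This follows from the hypothesis if
$|\FF|\le\theta$, and from Lemma \ref{lem:slalom} if $\FF$ is small. For
$S\in\mathcal S$ let $y_S$ be an $\w$-sequence listing the points $y_X$,
$X\in S$. Since $|\mathcal S|\cdot|N|<\cc$, we can choose by recursion a
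sequence of reals $\bar x=\seq{x_\zeta}_{\zeta<\lambda}$ such that
\[ x_\zeta\notin N[y_S,\bar x\rest\zeta]
\qquad\text{for all }S\in\mathcal S. \]

\begin{claim}
Let $\delta<\sigma^+$, and let $\bar y=\seq{y_{X_\eta}}_{\eta<\delta}$,
where each $X_\eta\in\FF$. Then $x_\zeta\in N[\bar y,\bar x\rest\zeta]$ for
fewer than $\lambda$ many $\zeta$.
\end{claim}

To prove the claim, let $\mathcal A\in N$ be a cofinal family of countable
subsets of $\delta$ of size less than $\lambda$; then
$\mathcal A\subset N$. Every real in $N[\bar y,\bar x\rest\zeta]$ lies in
$N[\bar y\rest a,\bar x\rest\zeta]$ for some $a\in\mathcal A$. Fix $a$.
Choose $S\in\mathcal S$ which contains $X_\eta$ for all $\eta\in a$. Let
$w$ be a real which codes, for each $\eta\in a$, a place at which
$y_{X_\eta}$ occurs in $y_S$. Then $\bar y\rest a\in N[y_S,w]$. By Corollary
\ref{cor:few}(2), we have $x_\zeta\in N[y_S,w,\bar x\rest\zeta]$ for only
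countably many $\zeta$. So there are at most $|\mathcal A|\cdot\aleph_0$
exceptions in all, and the claim follows.

\medskip
\noindent\emph{Collecting null sets.}
Split $\lambda$ into consecutive intervals $I_\beta$, $\beta<\lambda$, each
of order type $\iota$, and let $\bar x^\beta=\bar x\rest I_\beta$. We choose
sets $X_\eta\in\FF$ for $\eta<\delta=\sigma\cdot\iota^+$ (the ordinal
product), in $\iota^+$ rounds.

At round $\xi<\iota^+$ we are given
$\bar y_\xi=\seq{y_{X_\eta}}_{\eta<\sigma\cdot\xi}$. Consider each
$\beta<\lambda$ for which $N[\bar y_\xi,\bar x^\beta]$ contains a point of
$2^\iota$ that is random over $N[\bar y_\xi]$. Choose such a point
$u_{\xi,\beta}$, and choose $\alpha(\xi,\beta)<\theta$ such that
$u_{\xi,\beta}\in E_{\alpha(\xi,\beta)}$. At most $\lambda$ ordinals are
chosen in this round, so they are covered by $\sigma$ members of $\FF$.
List these members, with repetitions if necessary, as $X_\eta$ for
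$\sigma\cdot\xi\le\eta<\sigma\cdot(\xi+1)$.

Let $\bar y=\seq{y_{X_\eta}}_{\eta<\delta}$. Since $\delta<\sigma^+$, the
claim gives some $\beta$ such that
$x_\zeta\notin N[\bar y,\bar x\rest\zeta]$ for all $\zeta\in I_\beta$. By
Lemma \ref{lem:extract}, the point $u_{\xi,\beta}$ is then defined at every
round $\xi$.

Take a law of $(\bar y,\bar x^\beta)$. The block $\bar x^\beta$ has only
$\iota$ coordinates, and there are $\iota^+$ rounds. So by Fact
\ref{fact:mart}(2) there is some $\xi<\iota^+$ such that $\bar\bx^\beta$ and
the part of $\bar\by$ chosen from round $\xi$ on are conditionally
independent given $\bar\by_\xi$. By Lemma \ref{lem:transfer}(1),
$u_{\xi,\beta}$ is random over $N[\bar y]$. But $\alpha(\xi,\beta)$ belongs
to some $X_\eta$, and $u_{\xi,\beta}\in E_{\alpha(\xi,\beta)}$. This
contradicts \eqref{eq:avoid}.
\end{proof}

\subsection{When there are many countable sets}

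We now attach a column to each node of a tree of height $\w$, using
Proposition \ref{prop:first}. The abundance of countable sets provides a
branch along which the columns are eventually random over each of our
parameters. One of the rows along this branch escapes all the null sets.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\theta<\cc$ and that the null Borel sets $E_\alpha$, for
$\alpha<\theta$, cover $2^\w$. By Proposition \ref{prop:first} we have
$\cfw{\theta}\ge\cc>\theta$. In particular $\theta\ge\kappa$, by Lemma
\ref{lem:slalom}.

Let $\theta_*\le\theta$ be the least cardinal such that
$\cfw{\theta_*}>\theta$. Then $\theta_*\ge\kappa$, again by Lemma
\ref{lem:slalom}. Also $\cf\theta_*=\w$, since otherwise every countable
subset of $\theta_*$ is bounded, and minimality gives
$\cfw{\theta_*}\le\theta$. Fix an increasing sequence of cardinals
$\theta_n\ge\kappa$ with supremum $\theta_*$. Let $L_n$ be the set of
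sequences $s$ of length $n+1$ such that $s(k)<\theta_k$ for all $k\le n$,
and let $T=\bigcup_nL_n$. Note that $|L_n|=\theta_n$.

Let $\sigma<\kappa$ work for $\theta$ and for every $\theta_n$, and let
$\lambda=\sigma^+$. By Proposition \ref{prop:RG} we can fix:
\begin{itemize}
\item a family $\FF\subset[\theta]^{\le\lambda}$ of at most $\theta$
nonempty sets, such that every subset of $\theta$ of size at most
$\lambda$ is covered by at most $\sigma$ of them;
\item for each $n$, a family $\FF_n\subset[L_n]^{\le\lambda^+}$ of at most
$\theta_n$ sets, such that every subset of $L_n$ of size $\lambda^+$ is
covered by at most $\sigma$ of them.
\end{itemize}
Let $N$ be a $\lambda^{++}$-ground. As in the previous proof, choose points
$y_X\in(2^\w)^\lambda$, for $X\in\FF$, which satisfy \eqref{eq:avoid}.

\medskip
\noindent\emph{The columns.}
Well-order $T$ so that shorter sequences come first. For $W\in\FF_n$, let
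$\seq{s^W_\xi}_{\xi<\delta_W}$ list in increasing order the members of $W$
and all their nonempty initial segments; so $\delta_W<\lambda^{++}$. By
recursion on the well-ordering we choose $r_s\in 2^\lambda$ for $s\in T$,
writing $\bar r^W=\seq{r_{s^W_\xi}}_{\xi<\delta_W}$. The requirement for
$s\in L_n$ is:
\begin{equation}\label{eq:columns}
\text{if $s\in W\in\FF_n$ and $s=s^W_\xi$, then $r_s$ is random over
$N[\bar r^W\rest\xi]$.}
\end{equation}
This asks $r_s$ to avoid at most $\theta_n$ null sets, all of which have
already been determined. Since $\cfw{\theta_n}\le\theta<\cc$, Proposition
\ref{prop:first} provides such a point.

For $X\in\FF$, call a node $s\in L_n$ \emph{bad for} $X$ if $r_s$ is not
random over
\[ N[y_X,r_{s\rest1},\dots,r_{s\rest n}]. \]
At most $\lambda$ nodes are bad for $X$. Otherwise some $L_n$ contains
$\lambda^+$ of them, and so does some $W\in\FF_n$. But $y_X$ has only
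$\lambda$ coordinates. So by \eqref{eq:columns} and Corollary
\ref{cor:few}(1), for all but at most $\lambda$ many nodes $s=s^W_\xi\in W$,
the column $r_s$ is random over $N[y_X,\bar r^W\rest\xi]$. Such a node is
not bad for $X$, because $r_{s\rest1},\dots,r_{s\rest n}$ are finitely many
terms of $\bar r^W\rest\xi$.

\medskip
\noindent\emph{The branch.}
There is some $b\in\prod_n\theta_n$ such that for every $X\in\FF$, only
finitely many initial segments of $b$ are bad for $X$. To see this, let
$R_X\subset\theta_*$ be the union of the ranges of the nodes which are bad
for $X$; so $|R_X|\le\lambda$. If infinitely many initial segments of $b$
are bad for $X$, then the range of $b$ is contained in $R_X$. Every
countable subset of $\theta_*$ is contained in the range of some member of
$\prod_n\theta_n$. So if there were no $b$ as required, then every
countable subset of $\theta_*$ would be contained in some $R_X$. This
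would give
\[ \cfw{\theta_*}\le\theta\cdot\cfw{\lambda}=\theta, \]
contrary to the choice of $\theta_*$.

\medskip
\noindent\emph{The rows.}
Let $z_n=r_{b\rest(n+1)}$, and for $\zeta<\lambda$ let
$x_\zeta=\seq{z_n(\zeta)}_{n<\w}\in 2^\w$. Fix $X\in\FF$. There is some $k$
such that $z_n$ is random over $N[y_X,\bar z\rest n]$ for all $n\ge k$.
Apply Lemma \ref{lem:rows} to $\seq{z_{k+n}}_{n<\w}$, with the parameter
$(y_X,\bar z\rest k)$. For all but countably many $\zeta$, the real obtained
from $x_\zeta$ by deleting its first $k$ bits is random over $N[y_X]$.
Prefixing finitely many bits preserves randomness, so $x_\zeta$ is itself
random over $N[y_X]$. By \eqref{eq:avoid},
\begin{equation}\label{eq:countable}
x_\zeta\in\bigcup_{\alpha\in X}E_\alpha
\quad\text{for only countably many }\zeta<\lambda.
\end{equation}

Finally, for each $\zeta<\lambda$ choose $\alpha(\zeta)<\theta$ such that
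$x_\zeta\in E_{\alpha(\zeta)}$. The ordinals $\alpha(\zeta)$ are covered by
at most $\sigma$ members of $\FF$. Since $\lambda=\sigma^+$, some $X\in\FF$
contains $\alpha(\zeta)$ for uncountably many $\zeta$. This contradicts
\eqref{eq:countable}.
\end{proof}

\subsection{Consequences}

Let $\MM$ be the meager ideal, and let $\mathfrak r$, $\mathfrak u$ and
$\mathfrak i$ be the reaping, ultrafilter and independence numbers.

\begin{corollary}\label{cor:cichon}
If Lebesgue measure has a countably additive extension to all sets of
reals, then
\begin{gather*}
\add(\NN)=\add(\MM)=\cov(\MM)=\non(\NN)=\aleph_1,\\
\cov(\NN)=\non(\MM)=\cof(\MM)=\cof(\NN)=\mathfrak r=\mathfrak u=\mathfrak i=\cc.
\end{gather*}
\end{corollary}

\begin{proof}
The first line is known: it follows from $\non(\NN)=\aleph_1$. Every
cardinal in the second line lies between $\cov(\NN)$ and $\cc$ (see
\cite{Blass}), so Theorem \ref{thm:main} applies.
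\end{proof}

The two remaining entries of Cicho\'n's diagram, $\bb$ and $\mathfrak d$,
are not determined by the hypothesis. In Solovay's model they keep the
values which they had in the ground model.

\section{A small non-null subset of $2^\kappa$}

Columns also give the answer to Fremlin's second question.

\begin{theorem}\label{thm:non}
If $\kappa$ is real-valued measurable, then $\non(\NN_\kappa)=\aleph_1$.
Indeed, there are points $x_\zeta\in 2^\kappa$, for $\zeta<\w_1$, such that
every null set contains $x_\zeta$ for only countably many $\zeta$.
\end{theorem}

\begin{proof}
Let $N$ be an $\aleph_1$-ground. For $\alpha<\kappa$ let $N_\alpha\supset N$
be a $\lambda$-ground, for some uncountable $\lambda>\alpha$. By recursion
choose $z_\alpha\in 2^{\w_1}$ which is random over
$N_\alpha[\bar z\rest\alpha]$. This is possible because
$\cov(\NN_{\w_1})\ge\kappa$, by Proposition \ref{prop:first} and Lemma
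\ref{lem:slalom}. Let $x_\zeta=\seq{z_\alpha(\zeta)}_{\alpha<\kappa}$.

Let $E\subset 2^\kappa$ be a null Baire set. It depends on a countable set
of coordinates, which we list in increasing order as
$\seq{\alpha_n}_{n<\delta}$. So $E$ corresponds to a null set
$E'\subset 2^\delta$. Let $t$ be a real given by Lemma \ref{lem:code} for
$E'$ and $N$.

Fix $n<\delta$, and write $\alpha=\alpha_n$. By Lemma \ref{lem:slalom},
$\{\alpha_k:k<n\}$ is contained in a countable subset of $\alpha$ which
belongs to $N_\alpha$. So there is a real $w$ such that both $t$ and
$\seq{z_{\alpha_k}}_{k<n}$ belong to $N_\alpha[\bar z\rest\alpha,w]$. Take a
law of $(\bar z\rest\alpha,z_\alpha,w)$ over $N_\alpha$. By Fact
\ref{fact:mart}(2), for all sufficiently large $\gamma<\w_1$, the variables
$\bw$ and $\bz_\alpha\rest[\gamma,\w_1)$ are conditionally independent given
$(\bar\bz\rest\alpha,\bz_\alpha\rest\gamma)$. By Fubini's theorem,
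$z_\alpha\rest[\gamma,\w_1)$ is random over
$N_\alpha[\bar z\rest\alpha,z_\alpha\rest\gamma]$. Hence, by Lemma
\ref{lem:transfer}(1), it is random over $N_\alpha[\bar z\rest\alpha,w]$ for
all sufficiently large $\gamma$.

Choose one $\gamma<\w_1$ which is large enough for every $n<\delta$, and let
$z'_n=z_{\alpha_n}\rest[\gamma,\w_1)$. Since $N\subset N_{\alpha_n}$, each
$z'_n$ is random over $N[t,\seq{z'_k}_{k<n}]$. By Lemma \ref{lem:rows}, for
all but countably many $\zeta\in[\gamma,\w_1)$ the row
$\seq{z_{\alpha_n}(\zeta)}_{n<\delta}$ is random over $N[t]$. For such
$\zeta$ this row is not in $E'$, and so $x_\zeta\notin E$.
\end{proof}

\end{document}
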